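# Weak approximation on K3 surfaces via rational multisections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K3 surface $z^2=(x^3-1)(y^3-1)$ satisfies weak approximation over $\mathbf Q(\sqrt{-3})$. For every imaginary quadratic field we also give a K3 surface, over an explicit finite extension, that satisfies weak approximation outside an explicit finite set of places. To our knowledge these are the first K3 surfaces over number fields, with a rational point, for which either property has been proved. The approximating points can be taken on smooth rational saliently ramified multisections of one elliptic fibration.

## 1. Introduction

Let $X$ be a smooth projective variety over a number field $k$ with $X(k)\neq\emptyset$. It satisfies *weak approximation* if $X(k)$ is dense in $\prod_v X(k_v)$. It satisfies *weak weak approximation* if $X(k)$ is dense in $\prod_{v\notin S}X(k_v)$ for some finite set $S$.

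Skorobogatov [Sk] conjectured that the rational points of a K3 surface are dense in its Brauer–Manin set. By the finiteness theorem of [SZ], this predicts weak weak approximation for every K3 surface with a rational point. It has been an open problem to prove this in even one case. Elsenhans and Jahnel [EJ] wrote that "proving weak approximation, even for a single K3 surface, is presently out of reach".

### Previous results

- Swinnerton-Dyer [SD] proved 2-adic density of rational points on three diagonal quartics.
- Pannekoek [Pa] found, for each prime $p$, Kummer surfaces over $\mathbf Q$ with $p$-adically dense rational points. He also found one with simultaneous density at 331 primes.
- The strongest results are those of Konstantinou, Navone and Spencer [KNS], for $\mathrm{Kum}(E\times E)$ over $\mathbf Q$. They prove density at one prime at a time: for all large $p$ if $E$ is non-CM with a rational point of order 2, and for all $p$ if $E$ is $y^2=x^3-x$. For non-CM $E$ with no rational point of order 2, they prove simultaneous density at a specially constructed infinite set of primes.

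The Hilbert property, a consequence of weak weak approximation, is known for many K3 surfaces [CZ, GM]. The Hasse principle for certain Kummer surfaces is treated in [CS]. None of these results gives simultaneous approximation at all but finitely many places.

### New results

**Theorem A.** *Let $k=\mathbf Q(\sqrt{-3})$, and let $X/k$ be the K3 surface birational to $z^2=(x^3-1)(y^3-1)$. Then $X(k)$ is dense in $\prod_vX(k_v)$, the product over all places of $k$. In particular, Skorobogatov's conjecture holds for $X/k$.*

Now let $K$ be any imaginary quadratic field, with ring of integers $\mathcal O$. Choose $\lambda\in\overline{\mathbf Q}$ such that
$$E:\ y^2=f(x)=x(x-1)(x-\lambda)$$
has complex multiplication by $\mathcal O$. Put $k=K(\lambda)$ and $X=\mathrm{Kum}(E\times E)$, which is birational to $z^2=f(x_1)f(x_2)$. Since $j(E)$ is an algebraic integer, $\lambda$ and $1-\lambda$ are units outside 2. Let $N$ be the finite index of $\mathcal O[\frac12,\lambda]$ in $O_k[\frac12]$.

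**Theorem B.** *Let $S$ be the set of finite places of $k$ dividing $6N\operatorname{disc}(k)$. Then $X(k)$ is dense in $\prod_{v\notin S}X(k_v)$.*

Different fields $K$ give geometrically non-isomorphic surfaces, because the transcendental lattice has discriminant $4|\operatorname{disc}K|$.

Let $\omega$ be a primitive cube root of unity. The substitution $x\mapsto 1+(\omega-1)x$ in both variables identifies the surface of Theorem A with the case $\lambda=1+\omega$. We call this the *Eisenstein case*, and in it we put $S=\emptyset$.

Both theorems follow from the next one. Let $\pi:X\to\mathbf P^1$ be the elliptic fibration given by $x_1$. A multisection $B$ of $\pi$ is *saliently ramified* if $\pi|_B$ ramifies at a point of a smooth fibre [BT].

**Theorem C.** *In the situation of Theorem A or B, the following hold.*

1. *There is a finitely generated group $\Gamma\subset\operatorname{Aut}_k(X)$ all of whose orbits in $\prod_{v\notin S,\ v\nmid\infty}X(k_v)$ are dense.*
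2. *The $k$-points lying on saliently ramified multisections $B\cong\mathbf P^1_k$ of $\pi$ are dense in $\prod_{v\notin S}X(k_v)$.*

Part 1 is a K3 analogue of strong approximation for the Markoff surface [BGS, Ch].

Our proof needs the complex multiplication to be defined over $k$, so it gives no example over $\mathbf Q$. We make no claim over extensions of $k$. Indeed, by [BN], weak approximation fails for the surface of Theorem A over some finite extension.

### Method

Our construction resembles the method that Garbagnati and Salgado [GS] use for rank jumps. They use the Picard lattice to find smooth rational multisections defined over the ground field, and they obtain more of them from fibrewise translations and reflections. Salient ramification shows that such curves give points independent of the sections. We show that curves of this kind reach every adelic open set.

We find a second elliptic fibration with a hexagonal fibre. One of its reflections exchanges a section $H$ of $\pi$ with an exceptional curve $C$ (§2). Complex multiplication forces every point modulo a prime to lie on an exceptional curve or on a transform of $H$. This step is a variant, for $\mathcal O$-modules, of Pannekoek's use of procyclic twists.

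The main point is that a local point at an odd place can be moved to $c=C\cap H$ while $c$ stays fixed at the other places under consideration (§§4–5). The places can therefore be treated one after another.

## 2. Curves and automorphisms

All endomorphisms of $E$ are defined over $k$, and $E(\bar k)_{\rm tors}\cong K/\mathcal O$ as an $\mathcal O$-module [Si, Ch. II]. We normalise so that $a\in\mathcal O$ acts on $\operatorname{Lie}E$ as multiplication by $a$.

Let $\Sigma$ be the set of finite places outside $S$. Write $O_v$ for the valuation ring of $k_v$ and $\mathbf F_v$ for its residue field. We use the following properties, which follow from the definition of $S$.

- **(S1)** $\lambda$ and $1-\lambda$ are units at every $v\in\Sigma$.
- **(S2)** $\mathcal O[\lambda]$ is dense in $\prod_{v\in T}O_v$ for every finite $T\subset\Sigma$.
- **(S3)** Every $v\in\Sigma$ is unramified over $\mathbf Q$ with residue characteristic at least 5, except for the places $2$ and $\sqrt{-3}$ in the Eisenstein case.

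Write $(P,Q)$ for points of $A=E\times E$. For $\xi\in A[2]$ let $C_\xi\subset X$ be the exceptional curve over $\xi$. It is a copy of $\mathbf P(\operatorname{Lie}A)$, with coordinate the slope $s=dQ/dP$.

For $b\in E[2]$, let $H_b$, $V_b$, $D_b$ be the curves in $X$ coming from
$$\{Q=b\},\qquad \{P=b\},\qquad \{Q=P+b\}.$$
These twelve curves are pairwise disjoint. Each meets $C_\xi$ exactly when $\xi$ satisfies its equation. The intersection is then transversal, at $s=0$, $\infty$, $1$ respectively. All 28 curves are isomorphic to $\mathbf P^1_k$. Put
$$C=C_{(0,0)},\qquad H=H_0,\qquad V=V_0,\qquad c=C\cap H.$$
On $H$ we use the coordinate $x=x(P)$.

Let $G\subset \mathrm{SL}_2(\mathcal O)$ be generated by the maps
$$U_a(P,Q)=(P+aQ,Q),\qquad L_a(P,Q)=(P,Q+aP)\qquad(a\in\mathcal O).$$
The group $G$ acts on $X$ and preserves $C$. On slopes, $U_a$ acts by $1/s\mapsto 1/s+a$ and $L_a$ by $s\mapsto s+a$. Each $U_a$ fixes $H$ pointwise.

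Let $e\in E[2]$ be nonzero, and let $e',e''$ be the other two nonzero points. Consider
$$F_e=C+H+C_{(e,0)}+D_e+C_{(0,e)}+V .$$
Its components form a hexagon, in the order written. Put
$$\mu_e=\frac{x(e'')-x(e)}{x(e')-x(e)}.$$

**Lemma 2.1.** *There are $\iota_e,\tau_e\in\operatorname{Aut}_k(X)$ that preserve $F_e$, preserve the regular 2-form up to sign, and satisfy the following.*

*(a) $\iota_e$ is an involution exchanging $C$ with $H$, and $V$ with $C_{(e,0)}$.*

*(b) $\tau_e$ preserves every component of $F_e$. It multiplies each of the following coordinates by $\mu_e$:*
$$x-x(e)\ \text{ on } H,\qquad s\ \text{ on } C,\qquad 1/s-1\ \text{ on } C_{(e,0)}.$$

*In particular, both fix $c$.*

*Proof.* The divisor $F_e$ is nef, with $F_e^2=0$ and $F_e\cdot D_0=1$. So $|F_e|$ is an elliptic fibration over $k$ with section $D_0$, and $F_e$ is a fibre of type $I_6$ (see [Hu, Chs. 2 and 11]). Take $D_0$, which meets $C$, as zero section. The curves $R'=C_{(e',0)}$ and $R''=C_{(e'',0)}$ are sections meeting $H$.

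On the generic fibre define
$$\iota_e(m)=R'-m,\qquad \tau_e(m)=m+R''-R'.$$
These extend to automorphisms of the minimal surface $X$. They multiply the 2-form by $-1$ and $1$ respectively. Number the components of $F_e$ by $0,\dots,5\in\mathbf Z/6$ in the order written. Then $\iota_e$ acts by $j\mapsto1-j$, which gives (a).

The map $\tau_e$ preserves each component, so it fixes each node. On $H$ it fixes $\infty$ and $x(e)$, and sends $x(e')$ to $x(e'')$. This gives the first formula. At each node the two eigenvalues of $d\tau_e$ have product 1. Hence the multiplier at $s=0$ is $\mu_e$ on $C$ and $\mu_e^{-1}$ on $C_{(e,0)}$. The other fixed node is $s=\infty$ on $C$ and $s=1$ on $C_{(e,0)}$. The remaining formulas follow. ∎

Write $\iota,\tau$ for the automorphisms with $(x(e),x(e'),x(e''))=(0,1,\lambda)$, so that $\mu_e=\lambda$. In general $\mu_e$ is one of the six cross-ratios attached to $\lambda$. Thus, by (S1) and (S2), for $v\in\Sigma$:
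$$\mu_e\text{ and }1-\mu_e\text{ are }v\text{-units, and }\mathcal O[\mu_e]\to\mathbf F_v\text{ is onto.}\tag{1}$$

Let $\Gamma$ be the group generated by $G$, the translations by $A[2]$, and all $\iota_e,\tau_e$. It is finitely generated.

Let $v\in\Sigma$ be odd. Then $E$ has good reduction at $v$, and the Kummer construction gives a smooth projective model $\mathcal X/O_v$ on which $G$ acts. The 28 curves extend to copies of $\mathbf P^1_{O_v}$, with the same coordinates and incidences. We use the same letters for their reductions, and write $\bar m$ for the reduction of $m\in X(k_v)$.

We need $\iota_e$ and $\tau_e$ to be regular on $\mathcal X$ only near the hexagon. The argument is in the style of Matsusaka and Mumford.

**Lemma 2.2.** *Each $\varphi\in\{\iota_e,\tau_e,\tau_e^{-1}\}$ extends to a morphism on a neighbourhood of the closure $\mathcal F$ of $F_e$ in $\mathcal X$. Consequently the formulas of Lemma 2.1 hold modulo $v$, and $\overline{\varphi(m)}=\varphi(\bar m)$ whenever $\bar m\in F_e$.*

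*Proof.* The special fibre is integral and principal, so $\operatorname{Pic}\mathcal X=\operatorname{Pic}X$. The hexagon
$$H_{e'}+C_{(e,e')}+D_{e''}+C_{(e',e)}+V_{e'}+C_{(e',e')}$$
is disjoint from $F_e$, so it is another fibre of $|F_e|$. Its closure is disjoint from $\mathcal F$ and linearly equivalent to it. We obtain a morphism $\psi:\mathcal X\to\mathbf P^1_{O_v}$ with $\psi^*(\infty)=\mathcal F$.

The rational map $\varphi$ is defined on $\mathcal X$ outside codimension 2. It preserves a generator of $\Omega^2_{\mathcal X/O_v}$ up to sign. So it is étale, and hence an open immersion, wherever it is defined. The same holds for $\varphi^{-1}$. Thus $\varphi$ is an isomorphism in codimension 1.

Let $\mathcal L$ be very ample on $\mathcal X$, and let $\mathcal L'$ be the line bundle extending $\varphi^*\mathcal L$. It has positive degree on each component of the special fibre $\mathcal F_0$ of $\mathcal F$, since these degrees can be computed on the generic fibre. By openness of ampleness, $\mathcal L'$ is $\psi$-ample over a neighbourhood of the point $\psi(\mathcal F_0)$. Hence, for $a\gg0$ and then $b\gg0$, the bundle $\mathcal L'^{a}(b\mathcal F)$ is generated by global sections along $\mathcal F_0$. These sections are exactly the pullbacks of the sections of the very ample bundle $\mathcal L^a(b\mathcal F)$. So $\varphi$ is a morphism near $\mathcal F_0$. It is already a morphism on the generic fibre. ∎

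## 3. Completing the group

Put $\hat{\mathcal O}=\prod_{\mathfrak q}\mathcal O_{\mathfrak q}$ and $\hat G=\mathrm{SL}_2(\hat{\mathcal O})$. The group $G$ is dense in $\hat G$, because $\mathrm{SL}_2$ of a finite commutative ring is generated by elementary matrices.

Let $v$ be a finite place. A point of $X(k_v)$ off the exceptional curves has the form $\pm(P,Q)$ with $P,Q\in M=E^d(k_v)$, for a unique $d\in k_v^\times/k_v^{\times2}$. Here $E^d$ is the quadratic twist, and we view $M$ inside $E(k_v(\sqrt d))$. As $M$ is a profinite $\mathcal O$-module, it is an $\hat{\mathcal O}$-module $\prod M_{\mathfrak q}$. So $\hat G$ acts on these points.

The remaining points form the set $A[2]\times\mathbf P^1(k_v)$. On it $\hat G$ acts through $\hat{\mathcal O}\to\mathcal O/2$ and $\hat{\mathcal O}\to O_v$.

This extends the action of $G$ on $X(k_v)$ to $\hat G$, and $g\mapsto gm$ is continuous for each $m$. Let $\hat\Gamma$ be the free product of $\Gamma$ and $\hat G$. It acts diagonally on $X_T=\prod_{v\in T}X(k_v)$ for each finite $T\subset\Sigma$. By the density of $G$ in $\hat G$,
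$$\text{every closed }\Gamma\text{-stable subset of }X_T\text{ is }\hat\Gamma\text{-stable.}\tag{2}$$
We will show that $\hat\Gamma$ is transitive on $X_T$.

Complex multiplication enters through the following observation.

**(∗)** *Let $P,Q$ lie in a finite or profinite $\mathcal O$-module. Suppose that for each $\mathfrak q$, one of the components $P_{\mathfrak q},Q_{\mathfrak q}$ is an $\mathcal O_{\mathfrak q}$-multiple of the other. Then some $g\in\hat G$ sends $(P,Q)$ to a pair $(P',0)$. If the module is finite, we may take $g\in G$.*

This is clear one prime at a time. The hypothesis at $\mathfrak q$ holds in $\mathcal O_{\mathfrak q}$ and in every subquotient of $K_{\mathfrak q}/\mathcal O_{\mathfrak q}$. In particular, every nonzero $\xi\in A[2]$ has the form $g(e,0)$ with $g\in G$.

## 4. Moving a point modulo a prime

**Proposition 4.1.** *Let $w\in\Sigma$ be odd and let $m\in X(k_w)$. There is $\gamma\in\Gamma$ with $\gamma c=c$ and $\overline{\gamma m}\in C\setminus\{s=\infty\}$.*

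*Proof.* Put $\mathbf F=\mathbf F_w$. Let $Z\subset\Gamma$ be the subgroup fixing $C$ pointwise. It is normalised by $G$. Below, $\iota_e$ and $\tau_e^{\pm1}$ are applied only to points that reduce into $F_e$, so Lemma 2.2 justifies computing with reductions.

*Step 1. The point $\bar m$ lies on an exceptional curve or on $gH$ for some $g\in G$.*

Suppose that $\bar m=\pm(P,Q)$ with $P,Q\in E(\overline{\mathbf F})$. The group $E(\overline{\mathbf F})$ is torsion. Reduction on torsion points is surjective, since $E[n]$ is finite and flat over $O_w$. So $E(\overline{\mathbf F})$ is a quotient of $K/\mathcal O$. Apply (∗) to the finite module generated by $P$ and $Q$.

*Step 2. If $\bar m\in gH\setminus C$ and $e\ne0$, some element of $Z$ moves $\bar m$ into $C_{g(e,0)}$.*

After conjugating, we may assume $g=1$. For $j\ge0$, the automorphism $\tau^{-j}U_a\tau^j$ fixes $H$ pointwise and acts on $C$ by
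$$1/s\mapsto1/s+\lambda^ja.$$
By (1), these maps generate a group that is transitive on $C(\mathbf F)\setminus\{c\}$. Its conjugate by $\iota$ lies in $Z$ and is transitive on $H(\mathbf F)\setminus\{c\}$. The latter set contains $H\cap C_{(e,0)}$.

*Step 3. If $\bar m\in C_\xi$ with $\xi\neq0$, elements of $Z$ move $\bar m$ to every point of $C_\xi(\mathbf F)$.*

After conjugating by $G$, we may assume $\xi=(e,0)$. Let $\Delta$ be generated by $\tau_e$, $L_2$ and all the $U_a$. It preserves both $C$ and $C_\xi$.

On $C_\xi$, the element $\tau_e^jU_a\tau_e^{-j}$ acts by $1/s\mapsto1/s+\mu_e^ja$. By (1), the stabiliser of $s=0$ in $\Delta$ is transitive on the rest of $C_\xi(\mathbf F)$. Since $L_2$ moves $s=0$, the action of $\Delta$ on $C_\xi(\mathbf F)$ is doubly transitive.

Now consider $L_2$ and $\tau_eL_2\tau_e^{-1}$. On $C$ they are the translations $s\mapsto s+2$ and $s\mapsto s+2\mu_e$, so their commutator lies in $Z$. On $C_\xi(\mathbf F)$ each has exactly one fixed point, namely $\infty$ and $1/(1-\mu_e)$ respectively. These points differ, so the two permutations do not commute.

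Hence the normal subgroup $Z\cap\Delta$ of $\Delta$ acts nontrivially on $C_\xi(\mathbf F)$. A nontrivial normal subgroup of a doubly transitive permutation group is transitive.

*Step 4. Conclusion.*

We use only elements of $Z$, the $U_a$ and the $\iota_e$. All of these fix $c$.

Suppose that $\bar m\notin C$. Every $C_\xi$ meets some $gH$, so by Steps 1 and 3 we may assume $\bar m\in gH\setminus C$. Put $\ell=g(E[2]\times0)$. We first move $\bar m$ into a curve $C_{(e,0)}$ with $e\neq 0$.

- If $\ell$ contains a nonzero point $(e,0)$, use Step 2.
- Otherwise $\ell$ projects isomorphically onto the second factor. Since $E[2]\cong\mathcal O/2$, we have $\ell=\{(ab,b):b\in E[2]\}$ for some $a\in\mathcal O$. Fix $e\neq0$. Move $\bar m$ into $C_{(ae,e)}$ by Step 2, and then into $C_{(0,e)}$ by $U_{-a}$. Move it onto $V$ by Step 3, and then into $C_{(e,0)}$ by $\iota_e$.

Step 3 now moves $\bar m$ onto $H$, and $\iota$ moves it onto $C$.

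So in all cases we may assume $\bar m\in C$. If its slope is $\infty$, apply $U_1$. ∎

## 5. From the residue field to the local field

**Proposition 5.1.** *Let $T\subset\Sigma$ be finite, let $w\in T$ be odd, and let $m\in X(k_w)$. There is $\gamma\in\hat\Gamma$ such that $\gamma m=c$ in $X(k_w)$, and $\gamma c=c$ in $X(k_v)$ for every $v\in T\setminus\{w\}$.*

*Proof.* Call an element of $\hat\Gamma$ *allowed* if it fixes $c\in X(k_v)$ for all $v\in T\setminus\{w\}$. By Proposition 4.1 we may assume $\bar m\in C\setminus\{s=\infty\}$.

**Allowed translations.** Let $\mathfrak p$ be the prime of $\mathcal O$ below $w$, and let $\varpi$ be a uniformiser of $\mathcal O_{\mathfrak p}$. It is also a uniformiser of $O_w$, since $w$ is unramified over $K$. By (S2), for large $n$ the map
$$\mathcal O_{\mathfrak p}^{\,n+1}\to\prod_{v\in T,\ v\mid\mathfrak p}O_v,\qquad (a_j)\mapsto\sum_{j=0}^n\lambda^ja_j,$$
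is surjective. Regard $\mathcal O_{\mathfrak p}$ as a direct factor of $\hat{\mathcal O}$. Since $O_w$ is free over $\mathcal O_{\mathfrak p}$, there are $\mathcal O_{\mathfrak p}$-linear maps $a_j:O_w\to\mathcal O_{\mathfrak p}$ such that $\sum\lambda^ja_j(\beta)$ equals $\beta$ in $O_w$, and equals $0$ in $O_v$ for all other $v\in T$. For $\beta\in O_w$ put
$$\Lambda_\beta=\prod_{j=0}^n\tau^jL_{a_j(\beta)}\tau^{-j},\qquad \Upsilon_\beta=\prod_{j=0}^n\tau^{-j}U_{a_j(\beta)}\tau^{j}.$$
These elements fix $C(k_v)$ pointwise for $v\in T\setminus\{w\}$, so they are allowed. On $C(k_w)$ they act by $s\mapsto s+\beta$ and $1/s\mapsto1/s+\beta$. They therefore generate the action of $\mathrm{SL}_2(O_w)$, which is transitive on $C(k_w)$.

Since $\iota$ is allowed, it suffices to move $m$ into $C(k_w)\cup H(k_w)$ by an allowed element.

**Coordinates.** Let $t=-x/y$ be the parameter of the formal group of $E$. It satisfies $t(-P)=-t(P)$. The completion of $\mathcal X$ along the affine line $C\setminus\{s=\infty\}$ over $O_w$ has ring $O_w[u][[r]]$, where
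$$r=t(P)^2,\qquad u=t(Q)/t(P).$$
The points that reduce into $C\setminus\{s=\infty\}$ are the pairs $(r,u)\in\varpi O_w\times O_w$. Here $C$ is $\{r=0\}$, with $u=s$ on it, and $H$ is $\{u=0\}$.

By Lemma 2.2, $\tau$ acts on this ring, and
$$\tau^*u\equiv\lambda u\pmod r,\qquad \tau^*r\equiv\lambda^{-1}r\pmod{r^2}.\tag{3}$$
The first congruence is Lemma 2.1(b). For the second, the coefficient of $r$ in $\tau^*r$ is a unit of $O_w[u]$, hence a constant. Its value at $u=0$ is the multiplier of $\tau|_H$ at $c$, which is $\lambda^{-1}$.

**Case 1: $w$ is unramified over a prime $p\geq5$.** Put $r=\varpi\rho$. Let $O_w\langle\cdots\rangle$ denote power series whose coefficients tend to zero. By (3), the maps $\tau^{\pm1}$ are given by pairs of series in $O_w\langle\rho,u\rangle$, with
$$\tau^{\pm1}(\rho,u)\equiv(\lambda^{\mp1}\rho,\ \lambda^{\pm1}u)\pmod\varpi.\tag{4}$$

The formal logarithm is $\sum_{i\ge0} b_it^{2i+1}/(2i+1)$, with $b_i\in O_w$ and $b_0=1$. We have $\operatorname{ord}_p(2i+1)\le 2i/(p-1)\le i/2$. Hence $\log P=t(P)h(\rho)$ with $h\in1+\varpi O_w\langle\rho\rangle$. Put
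$$\rho'=\frac{(\log P)^2}{\varpi}=\rho\,h(\rho)^2,\qquad u'=\frac{\log Q}{\log P}=u\,\frac{h(\rho u^2)}{h(\rho)}.$$
This substitution is the identity modulo $\varpi$. So it is invertible, and (4) holds in the new coordinates too. Now $H$ is $\{u'=0\}$, and
$$L_a(\rho',u')=(\rho',u'+a).$$
This formula holds for $a\in\mathcal O$, and by continuity for $a\in\hat{\mathcal O}$.

Composing these formulas gives a series $\Psi\in O_w\langle y_0,\dots,y_n\rangle$, depending on $m$, such that
$$u'(\Lambda_\beta m)=u'(m)+\beta+\varpi\Psi\big(a_0(\beta),\dots,a_n(\beta)\big).$$
Each $a_j$ sends $\varpi^iO_w$ into $\varpi^i\mathcal O_{\mathfrak p}$. Therefore
$$\beta\mapsto-u'(m)-\varpi\Psi\big(a_0(\beta),\dots,a_n(\beta)\big)$$
is a contraction of $O_w$. At its fixed point $\beta$ we have $\Lambda_\beta m\in H(k_w)$.

**Case 2: the Eisenstein case, $w=(\sqrt{-3})$.** Here $O_w=\mathcal O_{\mathfrak p}=\mathcal O\otimes\mathbf Z_3$ and $\mathbf F_w=\mathbf F_3$. If $r(m)=0$, then $m\in C$ and we are done. Otherwise write $m=\pm(P,Q)$. Let $M_P$ be the set of points $R$ of the formal group with $t(R)\in t(P)O_w$. It contains $P$ and $Q$.

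Equivalently, $M_P$ consists of those $R\in E^{r(m)}(k_w)$ that lie in the formal group and satisfy $|t(R)|\le|t(P)|$. It is therefore an open pro-3 submodule of $E^{r(m)}(k_w)$, so it is a finitely generated $O_w$-module of rank one. The map
$$M_P\to\mathbf F_3,\qquad R\mapsto t(R)/t(P)\bmod\varpi,$$
is $O_w$-linear and sends $P$ to 1. So $P\notin\varpi M_P$.

If $M_P$ is torsion-free, it is thus generated by $P$. Then $Q=aP$ for some $a\in\mathcal O_{\mathfrak p}$, and the allowed element $L_{-a}$ moves $m$ into $H$.

If $M_P$ has torsion, it contains the two nonzero points $\pm R_0$ of $E[\sqrt{-3}]$. Then $r(m)$ lies in the single square class $t(R_0)^2k_w^{\times2}$. By (3),
$$r(\tau m)/r(m)\equiv\lambda^{-1}\equiv-1\pmod\varpi,$$
and $-1$ is not a square in $\mathbf F_3$. So $\tau m$ falls under the torsion-free case. Since $\tau$ is allowed, we are done. ∎

One finite place remains.

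**Proposition 5.2.** *In the Eisenstein case, $\hat\Gamma$ is transitive on $X(k_2)$.*

*Proof.* The field $k_2$ is the unramified quadratic extension of $\mathbf Q_2$, with ring of integers $\mathcal O_2$. So $\hat G$ is transitive on $C(k_2)$. Translations by $A[2]$, together with $\iota$, carry every $C_\xi$ and every $H_b$ to $C$. It therefore suffices to move a point $\pm(P,Q)$, with $P,Q\in M=E^d(k_2)$, onto some $H_b$.

We claim that $M$ has no point of order 4. If $R\in M$ and $2R=e\ne0$ lies in $E[2]$, then $x(R)\in k_2$ and
$$(x(R)-x(e))^2=f'(x(e)).$$
The three possible values of the right side are
$$\lambda=-\omega^2,\qquad 1-\lambda=-\omega,\qquad \lambda(\lambda-1)=-1.$$
Each is $-1$ times a square. But $-1$ is not a square in $k_2$, because $\mathbf Q_2(i)/\mathbf Q_2$ is ramified. This proves the claim.

By the logarithm, $M$ has an open submodule isomorphic to $\mathcal O_2$. Hence $M_2\cong\mathcal O_2\oplus E[2]$, and so $2M_2\cong\mathcal O_2$. For $\mathfrak q\neq(2)$ the module $M_{\mathfrak q}$ is finite, so it embeds in $K_{\mathfrak q}/\mathcal O_{\mathfrak q}$. Thus (∗) applies to $(2P,2Q)$. It gives $g\in\hat G$ such that the second coordinate of $g(P,Q)$ lies in $E[2]$. ∎

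## 6. Proofs of Theorems A, B and C(1)

**Finite places.** Let $T=\{w_1,\dots,w_n\}\subset\Sigma$, with the place 2 listed first if it occurs. Take any point of $X_T$. By Proposition 5.1 or 5.2, we can move its first component to $c$. If its first $i-1$ components equal $c$, then Proposition 5.1 moves the $i$-th component to $c$ and keeps the earlier ones at $c$.

So $\hat\Gamma$ is transitive on $X_T$. By (2), the closure of any $\Gamma$-orbit is all of $X_T$. This proves Theorem C(1).

**Archimedean places.** These are all complex, since $k\supset K$. Put $X_\infty=\prod_{v\mid\infty}X(k_v)$. Let $\Omega$ be the closure of $\bigcup_{\gamma\in\Gamma}\gamma H(k)$ in $X_T\times X_\infty$. It is $\Gamma$-stable. By weak approximation on $H\cong\mathbf P^1_k$, it contains every point whose components all lie on $H$.

Consider the real torus $\mathbf T=\prod_{v\mid\infty}E(k_v)$. By Kronecker's theorem, the elements $P$ that generate a dense subgroup of $\mathbf T$ are dense in $\mathbf T$. Fix such a $P$, and let $Q\in\mathbf T$ be arbitrary. Since $\mathbf T$ is connected, $j!P$ also generates a dense subgroup. So there are integers $n_j$ divisible by $j!$ with $n_jP\to Q$.

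Write $c_T=(c,\dots,c)\in X_T$. The point $L_{n_j}c$ is the point of slope $n_j$ on $C$, and it tends to $c$ at each finite place. Therefore
$$L_{n_j}\big(c_T,\pm(P,0)\big)\longrightarrow\big(c_T,\pm(P,Q)\big).$$
It follows that $\Omega\supset\{c_T\}\times X_\infty$. Since $\Gamma c_T$ is dense in $X_T$, we get $\Omega=X_T\times X_\infty$. Thus
$$\bigcup_{\gamma\in\Gamma}\gamma H(k)\ \text{ is dense in }\ \prod_{v\notin S}X(k_v).\tag{5}$$
This proves Theorems A and B. ∎

## 7. Proof of Theorem C(2)

Let $W$ be a nonempty open subset of $\prod_{v\notin S}X(k_v)$, defined by conditions at finitely many places. We must find a saliently ramified multisection isomorphic to $\mathbf P^1_k$ with a $k$-point in $W$.

**Excluding curves that come from elliptic curves in $A$.** Fix an odd prime $\mathfrak q$ of $\mathcal O$. Choose two further places $v_1,v_2\in\Sigma$, prime to the norm of $\mathfrak q$, that split completely in $k(E[\mathfrak q])$. Then $M_i=E(k_{v_i})$ satisfies $M_i\ne\mathfrak qM_i$. Shrink $W$ by requiring that the $v_i$-component be $\pm(P_i,Q_i)$, with $P_i,Q_i\in M_i$ and
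$$P_1\notin\mathfrak qM_1,\quad Q_1\in\mathfrak qM_1,\qquad P_2\in\mathfrak qM_2,\quad Q_2\notin\mathfrak qM_2.$$
These are nonempty open conditions. By (5) there are a curve $B=\gamma H$ and a point $m\in B(k)\cap W$. Write $m=\pm(P_m,Q_m)$ with $P_m,Q_m\in E^d(k)$.

Embed $k$ in $\mathbf C$. The curve in $A_{\mathbf C}$ lying over $B$ is irreducible, since $A$ contains no rational curve. Let $\tilde B$ be its normalisation, with its two maps $P,Q:\tilde B\to E$.

Suppose that $dP/dQ$ is constant on $\tilde B$, possibly $\infty$. Then the curve is a symmetric translate of an elliptic curve, hence a translate by a 2-torsion point. Its points therefore satisfy $2(aP+bQ)=0$ for some nonzero $(a,b)\in\mathcal O^2$. After scaling by $K^\times$, we may assume that $a$ and $b$ are not both in $\mathfrak q$. But the condition on $m$ at $v_1$ forces $a\in\mathfrak q$, and the condition at $v_2$ forces $b\in\mathfrak q$. This is a contradiction.

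So $dP/dQ$ is nonconstant and has a pole $q\in\tilde B$. Put $P_0=P(q)$ and $Q_0=Q(q)$.

**Producing salient ramification.** By compactness there are integers $n_j\to\infty$ such that $n_jQ_0\to0$ in $E(\mathbf C)$, and $n_jQ_m\to0$ at each place involved in $W$. Then $U_{n_j}m\in W$ for large $j$.

We may assume that $P_0\notin E[2]$ or that $Q_0$ is torsion. If neither holds, replace $(B,m)$ by its image under one such $U_{n_j}$. This replaces $P_0$ by $P_0+n_jQ_0\notin E[2]$ and leaves $Q_0$ and $Q_m$ unchanged.

Take a local parameter $z$ at $q$ and a flat coordinate on $E(\mathbf C)$. Write
$$P-P_0=\alpha z^a+\cdots,\qquad Q-Q_0=\beta z^b+\cdots,\qquad \alpha\beta\ne0,\quad 1\le a<b.$$
For large $n$, the equation $dP/dQ=-n$ has a solution $z_n\ne0$, with $z_n\to0$. The map $P+nQ$ ramifies at $z_n$, and its value there is
$$P_0+nQ_0+\big(1-a/b+o(1)\big)\alpha z_n^a .$$
Along $n=n_j$ these values tend to $P_0$. If $Q_0$ is torsion, then $n_jQ_0=0$ for large $j$, so the values also differ from $P_0$. In both of our cases they therefore lie outside $E[2]$ for large $j$.

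The singular fibres of $\pi$ lie over $x(E[2])$, and $A\dashrightarrow X$ is étale outside $A[2]$. Hence $\pi$ restricted to $U_{n_j}B$ ramifies at a point of a smooth fibre. This curve is isomorphic to $\mathbf P^1_k$ and contains the $k$-point $U_{n_j}m\in W$. ∎
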